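\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Failure of pathwise uniqueness\\ for Bessel SPDEs of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cS}{{\cal S}}
\newcommand{\hn}{\hat\nu}
\newcommand{\ep}{\varepsilon}
\newcommand{\fb}{\mathfrak b}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sg}{\operatorname{sg}}

\begin{document}
\maketitle

\begin{abstract}
We study the gradient diffusion of the Bessel bridge of dimension $\delta$, a
stochastic heat equation with additive white noise and a singular drift at $0$.
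For $\delta=3$ this is the equation with reflection of Nualart and Pardoux, and
for every $\delta\geq3$ it is a strong solution. We prove that for small $\delta$
it is not a function of its initial value and its noise: two copies which share
both can have different zero sets. The proof shows that the endpoint of an
excursion is driven by the noise at extremely small scales around it, so that
distinct endpoints move almost independently, however close they are.
\end{abstract}

\section{Introduction}

Let $\nu$ be the law of the Bessel bridge of dimension $\delta>0$ from $0$ to $0$
on $[0,1]$. The Bessel SPDE of dimension $\delta$ is the equation
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=\frac12\frac{\partial^2u}{\partial x^2}+\eta+\dot W,
\qquad u\geq0,\qquad u(t,0)=u(t,1)=0,
\end{equation}
where $\dot W$ is a space-time white noise and the drift $\eta$ makes $\nu$
reversible. For $\delta>3$ one has $\eta=\kappa/(2u^3)$ with
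$\kappa=(\delta-1)(\delta-3)/4$, see \cite{z03}. For $\delta=3$, $\eta$ is the
reflecting measure of \cite{np}. Zambotti \cite{z04} identified this measure as a
renormalized local time: if
\[
\int_0^tF(u(s,x))\,ds=\int_0^\infty F(a)\,\ell^a_{t,x}\,a^{\delta-1}da,
\]
then $\eta([0,t],dx)=\frac14\ell^0_{t,x}dx$. Elad Altman and Zambotti \cite{ez}
conjectured the continuation of this formula to $\delta<3$. For $\delta<1$ it is
\begin{equation}\label{drift}
\eta([0,t],x)=\frac\kappa2\int_0^\infty\Big(\ell^a_{t,x}-\ell^0_{t,x}
-\frac{a^2}2\,\partial_a^2\ell^a_{t,x}\big|_{a=0}\Big)\,a^{\delta-4}da.
\end{equation}

We take as the solution of (\ref{spde}) the stationary diffusion $u$ associated
with the closure of the form
\begin{equation}\label{form}
\cE(F,G)=\frac12\int\langle\nabla F,\nabla G\rangle\,d\nu,
\end{equation}
where $\nabla$ is the gradient in $L^2(0,1)$. Its martingale part is a cylindrical
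Brownian motion $W$. For $\delta\geq3$ this process is the unique strong solution
of (\ref{spde}), by \cite{z02,z03}. For $\delta=1,2$ it is the weak solution
constructed in \cite{ez,ea}. Whether pathwise uniqueness survives below dimension
$3$ was left open in \cite{ez}.

We prove that there is $\delta_0>0$ such that, for all $\delta<\delta_0$:
\begin{itemize}
\item[1.] The process $u$ is not a measurable function of $(u_0,W)$.
\item[2.] There are two copies $u,v$ of the process, with $u_0=v_0$ and driven by
the same $W$, whose zero sets differ with positive probability.
\item[3.] No approximation of (\ref{spde}) built from the initial value and the
noise converges in probability to this process.
\end{itemize}
The proof uses no formula for the drift, and we do not prove (\ref{drift}). Thus
pathwise uniqueness fails for every notion of solution which includes the
reversible diffusion. The constant $\delta_0$ is small, and we say nothing about
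$\delta=1$, the case related to critical wetting models \cite{deo}.

This contrasts with the one-dimensional situation. The Bessel process of dimension
$\delta<1$ also has a drift made of renormalized local times, but it is adapted to
its Brownian motion, because the Yamada--Watanabe theorem applies to its square.
For the heat equation with additive noise, the results known to us go in the same
direction: strong solutions exist for bounded measurable drifts \cite{gp} and for
drifts which are finite measures \cite{ablm}. The counterexample of Mueller,
Mytnik and Perkins \cite{mmp} has a degenerate H\"older diffusion coefficient.

In (\ref{spde}) the drift itself produces a rough diffusion coefficient. For small
$\delta$, a long excursion of the profile is usually followed by much smaller
ones. We call its right endpoint $T$ an \emph{edge}. The edge moves slowly, with
diffusivity at least of order $\delta$. We show that, up to an error whose energy
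is of order $\delta^{4/3}$, it is a martingale which uses only the noise in a tiny
neighbourhood of $T$. This holds at every scale. The distance between the edges of
two solutions therefore behaves like a Brownian motion even when it is very small,
and it leaves $0$. The same mechanism underlies the examples of Barlow
\cite{barlow} and the flows of Le Jan and Raimond \cite{ljr}. As in \cite{ljr}, we
detect it with two copies which are independent given the noise.

Section 2 defines the process and bounds the derivative of the Bessel law in its
starting point; this gives the lower bound on the diffusivity. In section 3 we
construct the approximate martingale by putting conductances in series. Section 4
estimates the errors and shows that they depend almost only on the profile near
the edge. In section 5 an induction on scales proves the main theorem.

\section{The Dirichlet form and the Bessel process}

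From now on $\delta$ is small, and
\[
\alpha:=1-\delta/2,\qquad d:=4-\delta,\qquad \ep:=\delta^{10}.
\]
We write $a\lesssim b$ if $a\leq Cb$, and $a\preceq b$ if
$a\leq C(\log\frac1\delta)^Cb$, with $C$ absolute. We set
$[a]:=(a\vee0)\wedge1$. A profile is denoted by $X$, the $\sigma$-field generated
by $X|_J$ by $\cF_J$, and the norm of $L^2(J)$ by $\|\cdot\|_J$. A cylinder function
is $f(\langle h_1,X\rangle,\dots,\langle h_n,X\rangle)$ with $f\in C_b^\infty$ and
$h_i$ smooth of compact support.

Let $P_b$ be the law of the Bessel process of dimension $\delta$ started at $b$,
and let $Z$ have law $P_0$. Let $Y^{b,t}$ be the Bessel bridge of dimension $d$
from $b$ to $0$ of length $t$, and let $\oplus$ denote concatenation of independent
paths. We use the following classical facts, see \cite{py,ry}.
\begin{itemize}
\item[(B1)] Under $P_b$ the first zero $\zeta$ has density
$p_b(t)=b^{2\alpha}t^{-1-\alpha}e^{-b^2/2t}/(2^\alpha\Gamma(\alpha))$, and given
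$\zeta=t$ the path is $Y^{b,t}\oplus Z$. The process killed at $\zeta$ has
transition density $\lesssim b^{2\alpha}b'\,t^{-1-\alpha}e^{-(b-b')^2/2t}$.
\item[(B2)] The zero set is Lebesgue-null. The excursion lengths have intensity
proportional to $\ell^{-1-\alpha}d\ell$, and given the zero set the excursions are
independent bridges $Y^{0,\ell}$. Moreover $X(x)^2-\delta x$ is a martingale, and
$(1-x/L)X(x/(1-x/L))$ is the bridge to $0$ of length $L$.
\item[(B3)] A bridge $Y$ of dimension $d$ on an interval $J$, with any endpoints,
dominates the modulus of a $3$-dimensional Brownian bridge. Hence it spends time
more than $t$ below $r$ with probability $\lesssim e^{-ct/r^2}$, and
$P(\|Y\|_I\leq r|I|)\lesssim e^{-c/r^2}$ for intervals $I\subset J$. Since
$d\geq3$, its law is a limit of log-concave perturbations of the Brownian bridge.
The Brascamp--Lieb inequality \cite{bl} gives, for either endpoint $x_0$ of $J$,
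\begin{equation}\label{BL}
\Var F(Y)\leq|J|\;E\int_J|x-x_0|\,|\nabla F(x)|^2dx.
\end{equation}
\end{itemize}

\begin{lemma}
The form (\ref{form}) on cylinder functions is closable. Its closure is a
quasi-regular, strongly local Dirichlet form.
\end{lemma}
{\bf Proof.} Let $F_n\to0$ and $\nabla F_n\to\Phi$ in $L^2(\nu)$, and fix a rational
$x$. Along a subsequence the same convergence holds conditionally on everything
but the shape of the excursion straddling $x$. This is a bridge of dimension
$d>3$, whose gradient form is closable \cite{z03}. So $\Phi$ vanishes on every
excursion, hence a.e. A closable gradient form on a separable Hilbert space is
quasi-regular and strongly local, see \cite[IV.4, V.1]{mr}. \quad$\square$

\medskip
Let $u$ be the associated diffusion started from $\nu$, let $L$ be its generator,
and let $\cE_\lambda:=\cE+\lambda\|\cdot\|_2^2$. For $\psi\in D(L)$ we have
$d\psi(u_t)=L\psi(u_t)dt+\langle\nabla\psi(u_t),dW_t\rangle$. For $F\in D(\cE)$ and
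an independent time $\theta$, the Lyons--Zheng decomposition \cite{fot} gives
\begin{equation}\label{LZ}
\int\E_X\sup_{t\leq\theta}|F(u_t)-F(u_0)|^2\,\nu(dX)\lesssim E[\theta]\;\cE(F).
\end{equation}
Bounded Lipschitz functions on $L^2$ belong to $D(\cE)$. Their gradient is the
a.e.\ derivative in smooth directions supported in $\{X>0\}$, so it is the same for
all the locally equivalent measures below. Two functions which agree on a set have
the same gradient a.e.\ on that set.

Let $m$ be the $\sigma$-finite law of the stationary Bessel process on $\mathbb R$
with marginal $b^{\delta-1}db$. It is invariant under $x\mapsto-x$, and its image
under
\[
\Theta_{x,S}X:=S^{-1/2}X(x+S\,\cdot\,)
\]
is $S^{\delta/2}m$. A \emph{window} is a pair $(x,S)$ with $0<S\leq\ep$ and
$|x-\frac12|+2S\leq\frac18$. When we work in a window, we apply $\Theta_{x,S}$ to
the profile, measure time in units of $S^2$, and replace $\nu$ by
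\[
\hn:=2^{-\alpha}\,\Gamma(\delta/2)\,S^{-\delta/2}\ \nu\circ\Theta_{x,S}^{-1}.
\]
The form is then $\frac12\int\|\nabla F\|^2d\hn$, and we keep the letters $u,\cE,L$.
For $R\leq1/(8S)$, the Bessel transition densities show that on $\cF_{[-R,R]}$
\begin{equation}\label{dens}
\hn=\varrho\cdot m,\qquad e^{-2S(X(-R)^2+X(R)^2)}\leq\varrho\leq2,
\end{equation}
where $\varrho$ depends only on $X(\pm R)$.

The main estimate of this section is the following. Derivatives of the Bessel law
in its starting point were studied in \cite{ea0}; we need an $L^2$ bound with the
right dependence on $\delta$.

\begin{proposition}\label{deriv}
For all cylinder functions $F$ and all $b,\ell>0$,
\[
|\partial_bE_bF|^2\lesssim\frac\ell\delta\,E_b\|\nabla F\|^2_{[0,\ell]}
+\frac1\ell\,E_bF^2.
\]
The same holds for bridges from $b$ to $0$ of length at least $2\ell$.
\end{proposition}
{\bf Proof.} The second assertion follows from the first by the change of
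variables in (B2). By scaling we take $\ell=1$. Set
\[
f(b,t):=EF(Y^{b,t}\oplus Z),\qquad g:=f(b,\cdot),\qquad
N_t^2:=E_b\big[F^2+\|\nabla F\|^2_{[0,1]}\,\big|\,\zeta=t\big].
\]
Then $\partial_bE_bF=\int p_b\,\partial_bf\,dt+\int g\,\partial_bp_b\,dt$, and we
must bound this by $C\delta^{-1/2}(E_bN_\zeta^2)^{1/2}$.

\medskip\noindent{\bf Step 1.}
The bridge $Y=Y^{b,t}$ solves $dY=dB+(\frac{d-1}{2Y}-\frac Y{t-x})dx$. The drift is
decreasing in $Y$, so $Y':=\partial_bY\in[0,1]$. Increase $b$ at unit speed and
shift $B$ at speed $-\int_0^{x\wedge1}Y'$. Then $Y(x)$ changes at speed
$(1-x)^+Y'(x)$, and Girsanov's theorem gives
\[
\partial_bf=E\langle\nabla F,(1-x)^+Y'\rangle+E\Big[F\int_0^{t\wedge1}Y'dB\Big].
\]
Thus $|\partial_bf(b,t)|\leq2N_t$.

\medskip\noindent{\bf Step 2.}
For $t<\zeta$ let $D(t,\zeta):=g(\zeta)-EF(Y^{b,t}\oplus Y^{0,\zeta-t}\oplus Z)$.
This is the effect of merging two adjacent excursions. We claim that
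\begin{equation}\label{merge}
{\cal A}g(t):=\int_0^\infty\frac{g(t+\ell)-g(t)}{\ell^{1+\alpha}}\,d\ell
=\int_t^\infty\frac{D(t,\zeta)}{(\zeta-t)^{1+\alpha}}\,d\zeta.
\end{equation}
In this step constants may depend on $F,b,\delta$. The function $F$ is Lipschitz
for the $L^1$ norm on a bounded interval. If $Y^{b,t}$ and $Y^{b,t'}$ are driven by
the same Brownian motion they are ordered, so their mean $L^1$ distance is a
difference of means and is $O(|t-t'|)$. Since the $h_i$ are smooth, $g$ is
Lipschitz. Also $|D(t,\zeta)|\leq C((\zeta-t)\wedge1)$.

Let the first excursion of $Z$ longer than $r$ start at $\sigma$ and have length
$\ell$. Then $E\sigma=O(r)$, and $\ell$ is independent of the past with density
$\alpha r^\alpha\ell^{-1-\alpha}$ on $(r,\infty)$. Replacing
$Y^{b,t}\oplus Z|_{[0,\sigma]}$ by $Y^{b,t+\sigma}$, and $g(t)$ by $g(t+\sigma)$, we get
\[
E\big[g(t+\sigma+\ell)-g(t+\sigma)-D(t+\sigma,t+\sigma+\ell)\big]=O(r).
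\]
Dividing by $\alpha r^\alpha$ and letting $r\to0$ proves (\ref{merge}).

Next, for bounded Lipschitz $g$,
\begin{equation}\label{flux}
\int g\,\partial_bp_b\,dt=\int j\,{\cal A}g\,dt,\qquad
j(t):=\frac{\alpha\sin\pi\alpha}\pi\,b\,t^{\alpha-2}e^{-b^2/2t}.
\end{equation}
It suffices to check this for $g=e^{-\lambda t}$. In that case
${\cal A}g=-\alpha^{-1}\Gamma(1-\alpha)\lambda^\alpha g$ and
$\int gp_b=\lambda^\alpha\Gamma(\alpha)^{-1}\int t^{\alpha-1}e^{-b^2/2t}g\,dt$.
The constant in $j$ is at most $\delta$.

\medskip\noindent{\bf Step 3.}
Split $j=j_1+j_2$ with a fixed smooth partition of unity, with $j_1$ supported in
$[0,\frac14]$ and $j_2$ in $[\frac18,\infty)$. Then $\int j_2{\cal A}g=\int qg$, where
$q(t)=\int_0^\infty(j_2(t-\ell)-j_2(t))\ell^{-1-\alpha}d\ell$. Treat $\ell<t/2$ and
$\ell>t/2$ separately. Each range loses at most a factor $1/(1-\alpha)=2/\delta$, so
\[
|q(t)|\lesssim1_{(t\geq1/8)}\;b\,(1+b^2/t)\,t^{-1-\alpha}e^{-b^2/2t}.
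\]
Hence $\int q^2/p_b\lesssim b^\delta(1\wedge b^{-2\alpha})\leq1$ and
$|\int j_2{\cal A}g|\lesssim(E_bF^2)^{1/2}$.

\medskip\noindent{\bf Step 4.}
We estimate $D(t,\zeta)$ for $t\leq\frac14$, conditionally on $\zeta$. The path
$Y^{b,t}\oplus Y^{0,\zeta-t}$ is $Y:=Y^{b,\zeta}$ conditioned to vanish at $t$. Let
$J=(t-t_1,t+t_2)\subset(0,\zeta)$. Outside $J$, the conditioned law has density
$\rho_J=k_J/k_{(0,\zeta)}$ with respect to the law of $Y$, where
\[
k_J=\Big(\frac{|J|}{t_1t_2}\Big)^{d/2}
\exp\Big(-\frac{a^2t_2}{2t_1|J|}-\frac{a'^2t_1}{2t_2|J|}\Big)\frac1{\Phi(aa'/|J|)}.
\]
Here $a,a'$ are the values of $Y$ at the ends of $J$, and
$\Phi(z)=\Gamma(\alpha+1)(2/z)^\alpha I_\alpha(z)\geq1=\Phi(0)$. The $\rho_J$ form a
martingale of mean $1$ as $J$ decreases, and $E[F(1-\rho_J)]\to D(t,\zeta)$ as $J$
shrinks to $t$. For $J\subset J'$,
\begin{equation}\label{incr}
|E[F(\rho_J-\rho_{J'})]|^2\leq E\big[\Var(F\,|\,\cF_{J'^c})\big]\ \Var\rho_J.
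\end{equation}
We sum along a chain of intervals whose lengths at most double, and use (\ref{BL}).
Let $t_*:=t\wedge(\zeta-t)$ and $e_*:=\exp(\frac{b^2}{2t}-\frac{b^2}{2\zeta})$.

For $J=(t-r,t+r)$ with $r\leq t_*$ we have
$\Var\rho_J\leq\sup\rho_J\lesssim e_*(t_*/r)^2$. The intervals with $r=2^{-k}t_*$
therefore contribute at most $C\sqrt{e_*}\,t_*\,n(t)$, where
\[
n(t):=\sum_{k\geq0}\Big(E\|\nabla F\|^2_{(t-2^{-k}t_*,\,t+2^{-k}t_*)}\Big)^{1/2}.
\]
By Fubini's theorem, the average of the $k$-th term over a range of $t$ on which
$t_*$ varies by a factor $2$ is $\lesssim2^{-k/2}N_\zeta$. In the integrals below we
may thus replace $n(t)$ by $N_\zeta$. For the larger intervals there are two cases.

\emph{The case $t\geq\zeta/2$.} Then $\zeta\leq\frac12$. Take $J=(\zeta-r,\zeta)$
with $r=2t_*,4t_*,\dots,\zeta$. Here $\rho_J$ is a constant at most $4e_*$ times
$\exp(-a^2t_*/(2r(r-t_*)))$, and $Ea^4\lesssim r^2(1+b^2/\zeta)^2$. So
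$\Var\rho_J\lesssim e_*^2(1+b^2/\zeta)^2(t_*/r)^2$, and (\ref{incr}) is at most
\[
Ce_*^2(1+b^2/\zeta)^2\,t_*^2\;E\int_{J'}\frac{\zeta-x}r\,|\nabla F(x)|^2dx.
\]
The last expectations sum to $\lesssim N_\zeta^2$. By Cauchy--Schwarz these
intervals contribute at most
$Ce_*(1+b^2/\zeta)\,t_*\sqrt{\log(\zeta/t_*)}\,N_\zeta$. We have
$j(t)e_*\lesssim\delta b\zeta^{\alpha-2}e^{-b^2/2\zeta}$ and
$\int_0^{\zeta/2}r^{-\alpha}\sqrt{\log(\zeta/r)}\,dr\lesssim\delta^{-3/2}\zeta^{1-\alpha}$.

\emph{The case $t<\zeta/2$.} Take $J=(0,r)$ with $r=2t,4t,\dots,\zeta\wedge1$. Then
\[
\Var\rho_J\leq\sup\rho_J-1\lesssim\sqrt{e_*}\,(t+b^2)/r.
\]
If $\zeta>1$ there is a last term $E[F(\rho_{(0,1)}-1)]$, which we bound by
Cauchy--Schwarz. The total is
$\lesssim\sqrt{e_*(t+b^2)(\zeta\wedge1)}\,N_\zeta$. Since $e_*\geq e^{b^2/4t}$, we have
$j(t)\sqrt{e_*(t+b^2)}\lesssim\delta bt^{\alpha-3/2}e^{-b^2/2\zeta}$.

Integrating in $t$ in both cases,
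\[
\int_0^\zeta\frac{j_1(t)\,|D(t,\zeta)|}{(\zeta-t)^{1+\alpha}}\,dt
\lesssim\delta^{-1/2}\,p_b(\zeta)\ b^{1-2\alpha}(\zeta\wedge1)^\alpha(1+b^2/\zeta)\ N_\zeta.
\]
Under $P_b$, the second moment of $b^{1-2\alpha}(\zeta\wedge1)^\alpha(1+b^2/\zeta)$ is
$\lesssim b^{2-4\alpha}(1\wedge b^{2\alpha})\leq1$. By (\ref{merge}), (\ref{flux}) and
Cauchy--Schwarz the proof is complete. \quad$\square$

\medskip
We draw two consequences. Under $m$ or $\hn$, let $\Pi_x$ be the conditional
expectation given $\cF_{(-\infty,x]}$. For a cylinder function $F$, $\Pi_xF$ depends
on $X(x)$ and on integrals of $X$ to the left of $x$. We write $\partial_xF$ for its
derivative in $X(x)$, which is controlled by Proposition \ref{deriv}.

Let $Q:=R^{-1}\int_x^{x+R}\Pi_{x'}dx'$. Differentiating gives
\begin{equation}\label{Q}
\nabla QF=\hat Q\nabla F+{\cal Z}F,
\end{equation}
\[
\hat Q\Psi(y):=\frac1R\int_x^{x+R}1_{(y<x')}\Pi_{x'}\Psi(y)\,dx',\qquad
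{\cal Z}F(y):=\frac1R\,1_{[x,x+R]}(y)\,\partial_yF.
\]
The operator $\hat Q$ is a symmetric contraction on square-integrable vector
fields. By Proposition \ref{deriv},
\begin{equation}\label{Z}
\|{\cal Z}F\|_2^2\lesssim\frac{\ell^2}{\delta R^2}\,\|\nabla F\|_2^2
+\frac1{\ell R}\,\|F\|_2^2.
\end{equation}
By approximation, $Q$ preserves bounded Lipschitz functions and these formulae
extend to the domain of the form. They also hold with left and right exchanged.

Next let $B$ be the Brownian motion driving $X$ under $m$. By It\^o's formula on
$\{X>0\}$ and martingale representation, $d\,\Pi_xF=\partial_xF\,dB_x$. Hence, for
an adapted $(y_x)_{|x|\leq2}$, bounded $H$ and $\ell\leq1$,
\begin{equation}\label{P}
\Big|\int H\Big(\int y_x\,dB_x\Big)dm\Big|\lesssim
\frac\ell{\sqrt\delta}\,\|y\|_2\,\|\nabla H\|_2+\frac1{\sqrt\ell}\,\|y\|_1\,\|H\|_\infty,
\end{equation}
where the norms of $y$ refer to $m\otimes dx$.

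Inequality (\ref{P}) remains true with $\hn$ in place of $m$ on the left and in
$\|\nabla H\|_2$. Indeed it involves $\nabla H$ only on $[-4,4]$, and we may apply it
to $\varrho\cdot\hn[H\,|\,\cF_{[-5,5]}]$, after approximating $X(\pm5)$ by local
averages. By (\ref{dens}) the norms grow by at most a factor $2$. We call this the
\emph{transfer argument}.

\section{An almost harmonic coordinate for the edge}

Let $\beta:=1/\log\frac1\delta$, $c(a):=[a/\beta-1]$, $J:=[-\frac32,\frac52]$ and
$J':=[-\frac74,\frac{11}4]$. Define
\[
T:=\inf\{x\geq-3:X(x)=0\},\qquad
\tau:=-\frac32+\int_Jc(X),\qquad A:=\int_{-4}^{-3}X^2.
\]
Thus $T$ is the edge and $\tau$ is a rough Lipschitz estimate of it. Let
$\chi\in[0,1]$ be a piecewise linear function of $\tau$ times one of $A$, which
equals $1$ if $\tau\in[0.35,0.65]$ and $A\geq2\beta^4$, and vanishes unless
$\tau\in(0.3,0.7)$ and $A>\beta^4$. We choose it with Lipschitz constant $\preceq1$.

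\begin{proposition}\label{phi}
There is a Lipschitz function $\varphi:L^2(J')\to[0,1]$ such that, in every window:
\begin{itemize}
\item[1.] $\cE(\varphi)\lesssim1/\delta$ and $\hn(\chi>0)\preceq1$. On $\{\chi>0\}$,
outside a set of measure $\preceq\delta$, we have $T\in[0,1]$ and
$|\varphi-T|\leq\ep^8$.
\item[2.] $\displaystyle\int_{\{\chi>0\}}\int_{|y-\varphi|\geq\ep^8}
|\nabla\varphi(y)|^2\,dy\,d\hn\preceq\delta^{4/3}$.
\item[3.] For all bounded $H\in D(\cE)$,
\[
|\cE(\varphi,\chi H)|\preceq\delta^{2/3}\big(\|\nabla(\chi H)\|_2
+\delta^{-1}\|\chi H\|_2\big).
\]
\end{itemize}
\end{proposition}

We work under $\mu:=A\cdot m$, which favours profiles with an excursion arriving
from the left. For $a\geq1$ and $t\in J$ let
\[
\gamma_a(X,t):=\int_J\Big(1_{(x<t)}\big(1-c(X/a)\big)+1_{(x>t)}\,c(aX)\Big)dx,
\qquad\gamma_a:=\min_t\gamma_a(\cdot,t).
\]
This measures how far $X$ is from having a single edge at $t$. Clearly
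$|\tau-t|\leq\gamma_a(X,t)$.

\begin{lemma}\label{slow}
There are Lipschitz functions $\tilde\tau,\tilde\gamma$ on $L^2(J')$, everywhere
within $10^{-4}$ of $\tau$ and $\gamma_4$ respectively, such that
$\Gamma:=\|\nabla\tilde\tau\|^2+\|\nabla\tilde\gamma\|^2$ satisfies
\[
\int_{\{\tau\leq0.8\}}\Gamma\,d\mu\preceq\delta^{1/3},\qquad
\int_{\{\gamma_4\geq9\cdot10^{-4}\}}\Gamma\,d\mu\preceq\delta^{4/3}.
\]
\end{lemma}
{\bf Proof.} Let $N:=\delta^{-2/3}$ and $h:=10^{-6}$. Call an excursion long if it is
longer than $h$, and let $U=U(X)$ be the union of the long excursion intervals. Let
${\cal G}$ be the set of profiles such that:
\begin{itemize}
\item[(G1)] The points of $\partial U\cap J'$ are at least $h$ apart.
\item[(G2)] If an open interval $I\subset J'$ has length $h$, or has length in
$[e^{-5N},h]$ and an endpoint in $\partial U$, then $\|X\|_I\geq2\beta|I|$ when
$I\subset U$, and $\|X\|_I\leq\beta|I|$ when $I\cap U=\emptyset$.
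\item[(G3)] $X\leq e^{-2N}$ within distance $e^{-5N}$ of $\partial U\cap J'$, and
$\int_{U\cap J}(X\vee e^{-2N})^{-2}\leq N^{3/2}$.
\item[(G4)] $\|c(aX)-1_U\|_{L^1(J)}\leq10^{-5}$ for all $a\in[\frac14,4]$.
\end{itemize}

\noindent{\bf Step 1.}
Let $\iota(a):=[2+N^{-1}\log a]$ and $\Psi(X):=1_U\,\iota(X)\in L^1(J)$. We claim that
\[
\|\Psi(X)-\Psi(X')\|_{L^1(J)}\lesssim\beta^{-1}\|X-X'\|_{J'},\qquad X,X'\in{\cal G}.
\]
On $U(X)\cap U(X')$ this follows from (G3) and Cauchy--Schwarz. By (G1), boundedly
many components $I$ of $U(X')\setminus U(X)$ meet $J$. If $|I|\geq h$, then
$\|X-X'\|_{J'}\geq\beta h$ by (G2), and the claim is trivial. Otherwise $I$ has one
endpoint in $\partial U(X)$ and one in $\partial U(X')$. Then either
$|I|\leq\beta^{-1}\|X-X'\|_I$ by (G2), or $\iota(X')=0$ on $I$ by (G3). Exchanging
$X$ and $X'$ finishes the claim.

Let $\Phi(f)$ be $-\frac32+\int_Jf$ or $\min_t\|f-1_{(-\infty,t)}\|_{L^1(J)}$. By (G3)
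and (G4), on ${\cal G}$ the function $\Phi\circ\Psi$ is within $10^{-4}$ of $\tau$ or
$\gamma_4$ respectively. Extend it to $L^2(J')$ with the same Lipschitz constant,
and truncate it so that it stays within $10^{-4}$ of that function everywhere. This
defines $\tilde\tau$ and $\tilde\gamma$, with $\Gamma\preceq1$.

By (G3), ${\cal G}$ is a countable union of sets on each of which
$\Psi=1_{U'}\iota(X)$ for a fixed $U'\subset U$. Therefore, a.e.\ on ${\cal G}$,
\[
\Gamma\leq2N^{-2}\int_{U\cap J}(X\vee e^{-2N})^{-2}\leq2\delta^{1/3}.
\]

\noindent{\bf Step 2.}
The measure $\mu$ is the average of $\mu_x:=X(x)^2m$ over $x\in[-4,-3]$. Let $T_1$ be
the first zero after $x$, and $n$ the number of long excursions which begin in
$(T_1,3)$. By (B1), $\mu_x(T_1\leq3)\lesssim1$, and $X(x)$ has Gaussian tails on this
event. Since $E_0X(y)^2=\delta y$, the Markov property gives
$\mu_x(n\geq k)\lesssim\delta^k$ for $k=1,2$.

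If (G4) fails, there are two possibilities. The first is that $X<8\beta$ on a subset
of $U\cap J$ of measure $5h$. This has measure $\lesssim e^{-c/\beta^2}$, by (B3) and
because $P_b(\min_{[0,7]}X\leq1)\lesssim e^{-cb^2}$. The second is that at least two
excursions after $T_1$ reach height $\beta/4$ before position $3$. By Doob's
inequality this has measure $\preceq\delta^2$. So (G4) fails with measure
$\preceq\delta^2$. In particular $\mu(\tau\leq0.8)\lesssim1$.

Now condition on $T_1\leq3$ and on the positions of the $n$ long excursions. In the
gaps, $X$ is a Bessel bridge or process from $0$, conditioned on an event of
probability $1-O(\delta)$. So there $EX(y)^2\lesssim\delta\,\dist(y,\partial\,{\rm gap})$.
We use Markov's inequality in the gaps and (B3) in the excursions, over $O(N)$
dyadic lengths. It follows that (G2) and the first part of (G3) fail with
probability $\preceq N\delta$. The integral in (G3) has mean $\lesssim N$. So (G2) or
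(G3) fails with conditional probability $\preceq N\delta+N^{-1/2}=2\delta^{1/3}$.

Since (G1) holds when $n=0$, we get
$\mu(\{\tau\leq0.8\}\setminus{\cal G})\preceq\delta^{1/3}$, and the first bound follows.
For the second, assume (G4). If $n=0$, or if $n=1$ and the gap after $T_1$ is shorter
than $h$, then $\gamma_4<10^{-4}$. If $n=1$ and the gap is longer, (G1) holds. Thus
$\{\gamma_4\geq9\cdot10^{-4}\}$ has measure $\preceq\delta$, and its part outside
${\cal G}$ has measure $\preceq\delta\cdot\delta^{1/3}+\delta^2$. \quad$\square$

\medskip\noindent
{\bf Proof of Proposition \ref{phi}.}

\noindent{\bf Step 1.}
We need a rule, consistent under dyadic scaling, which decides on which side of a
point $x$ the edge lies. Let
\[
\tau_i(x):=\int_{-1}^1c(\Theta_{x,2^{-i}}X)-1.
\]
Let $\sg(x)$ be the sign of $\tau_i(x)$ for the first $i\geq0$ with
$|\tau_i(x)|\geq\frac14$, and $+$ if there is none. Define $\sg'(x)$ in the same way
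starting from $i=1$. Suppose that $\gamma_2(X,t)\leq10^{-2}$ and $x\in[0,1]$. For
$i=0,1$, $\tau_i(x)$ is then within $0.02$ of $2^i(t-x)$ truncated to $[-1,1]$. Hence
\begin{equation}\label{sign}
\sg(x)=\sg'(x),\quad\hbox{and this is the sign of $t-x$ if $|t-x|\geq0.14$.}
\end{equation}

Let ${\cal C}$ be the set of bounded Lipschitz functions $\sigma$ on $L^2(-2,3)$ with
\[
\sigma=0\ \hbox{ on }\{\gamma_2\leq10^{-2},\ \sg(0)=-\},\qquad
\sigma=1\ \hbox{ on }\{\gamma_2\leq10^{-2},\ \sg(1)=+\}.
\]
By (\ref{sign}), $\tau\leq0.15$ on the first set and $\tau\geq0.85$ on the second. Set
\[
\cD_a(\sigma):=\int\!\!\int_{|y-\sigma|\geq a}|\nabla\sigma(y)|^2\,dy\,d\mu,\qquad
D_*:=\inf_{\cal C}\cD_0.
\]
The function $\sigma_*:=[2\tilde\tau-\frac12]$ is in ${\cal C}$, so
$D_*\preceq\delta^{1/3}$ by Lemma \ref{slow}.

\medskip\noindent{\bf Step 2.}
Let $\omega:=[3-2000\tilde\gamma]$. Then $\omega=1$ if $\gamma_4\leq9\cdot10^{-4}$, and
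$\omega>0$ implies $\gamma_4\leq2\cdot10^{-3}$. For $\sigma\in{\cal C}$ with values in
$[0,1]$, we put two half-size copies in series:
\[
\sigma_i:=\sigma\circ\Theta_{i/2,1/2}\quad(i=0,1),\qquad
\cS\sigma:={\rm median}\Big(\sigma_*-\omega,\ \frac{\sigma_0+\sigma_1}2,\ \sigma_*+\omega\Big).
\]
This is a Lipschitz function on $L^2(J')$ with values in $[0,1]$. On $\{\omega>0\}$
both rescaled profiles satisfy $\gamma_2\leq10^{-2}$, so
\begin{equation}\label{child}
\sigma_i=0\ \hbox{ if }\sg'(i/2)=-,\qquad\sigma_i=1\ \hbox{ if }\sg'((i+1)/2)=+.
\end{equation}
On $\{\omega=0\}$ we have $\cS\sigma=\sigma_*$. Together with (\ref{sign}), this shows
that $\cS\sigma\in{\cal C}$. We claim that for all $a\geq0$
\begin{equation}\label{series}
\cD_{a/2}(\cS\sigma)\leq(1+2\delta\beta^{-2})\,\cD_a(\sigma)+r_\delta,
\qquad r_\delta\preceq\delta^{4/3}.
\end{equation}

Outside the set $\{\omega>0,\ \cS\sigma=(\sigma_0+\sigma_1)/2\}$ we have $\omega<1$
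and $\nabla\cS\sigma=\nabla(\sigma_*\pm\omega)$. By Lemma \ref{slow} this part
contributes $r_\delta$. Inside that set, (\ref{child}) gives $\sigma_0=1$ or
$\sigma_1=0$. So $\cS\sigma=(i+\sigma_i)/2$ for some $i$, and the gradient vanishes
unless $\sg'(i/2)=+$. In that case (\ref{sign}) implies the event
\[
E_i:=\big\{\|X\|^2_{[x_i-1/2,\,x_i]}\geq\beta^2\big\},\qquad x_i:=i/2-1.
\]
Now $\sigma_i$ is $\cF_{[x_i,\infty)}$-measurable. With $b=X(x_i)$, by (B2) and Markov's
inequality,
\[
m\big[A1_{E_i}\,\big|\,\cF_{[x_i,\infty)}\big]
\leq b^2+\frac\delta2+\frac{5\delta}2\cdot\frac{b^2+\delta/2}{2\beta^2},\qquad
m\big[A\circ\Theta_{i/2,1/2}\,\big|\,\cF_{[x_i,\infty)}\big]=2b^2+\frac{3\delta}2.
\]
The ratio of the two is at most $\frac12(1+2\delta\beta^{-2})$. Moreover
$\Theta_{i/2,1/2}$ multiplies $L^2$ norms by $2$ and maps $m$ to $2^{-\delta/2}m$. So
each $i$ contributes at most $\frac12(1+2\delta\beta^{-2})\cD_a(\sigma)$, which proves
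(\ref{series}).

Choose $\sigma\in{\cal C}$ with values in $[0,1]$ and $\cD_0(\sigma)\leq D_*+\delta^2$.
Let $k$ be minimal with $4\cdot2^{-k}\leq\ep^8$, and set $\varphi:=\cS^k\sigma$. Since
$k\preceq1$ and $\cD_3(\sigma)=0$,
\begin{equation}\label{nearmin}
\cD_0(\varphi)-D_*\preceq\delta^{4/3},\qquad\cD_{\ep^8}(\varphi)\preceq\delta^{4/3}.
\end{equation}
On $\{\chi>0\}$ we have $\hn\leq2m\preceq\mu$. This gives point 2 and
$\hn(\chi>0)\preceq1$. Since $m[A\,|\,\cF_{J'}]\geq\delta$, also
$\cE(\varphi)\lesssim1/\delta$.

\medskip\noindent{\bf Step 3.}
By the proof of Lemma \ref{slow}, on $\{\chi>0\}$ we have $T=T_1\in[0,1]$ outside a
set of $\mu_x$-measure $\preceq\delta$. Let $r=2^{-i}$ with $i\leq k$. Consider
\[
\{y\in J\cap[T-4r,T]:X(y)<8\beta\sqrt r\}\ \cup\ \{y\in[T,T+4r]:X(y)>\beta\sqrt r/4\}.
\]
By (B3) and Markov's inequality, outside a further set of measure $\preceq\delta$
this has length at most $10^{-4}r$ for every $i$.

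Call a dyadic subinterval of $[0,1]$ near if its distance to $T$ is at most its
length. After rescaling to a near interval we then have $\omega=1$, so $\cS$ acts
there as the plain average. By (\ref{sign}) and (\ref{child}), a half of it which is
not near contributes $1$ if it is to the left of $T$, and $0$ otherwise. Only near
intervals of generation $k$ remain undetermined, so
$|\varphi-T|\leq4\cdot2^{-k}$. This proves point 1.

\medskip\noindent{\bf Step 4.}
Let $H'$ be bounded and Lipschitz on $L^2(-2,3)$, and zero unless
$\tau\in(0.3,0.7)$. Then $\varphi+tH'\in{\cal C}$ for all real $t$, and
(\ref{nearmin}) gives
\begin{equation}\label{harm}
\Big|\int\langle\nabla\varphi,\nabla H'\rangle\,d\mu\Big|
\preceq\delta^{2/3}\,\cD_0(H')^{1/2}.
\end{equation}

We first prove point 3 under $m$, for Lipschitz $H$. Let $H_1:=Q(\chi H)$, with $Q$
averaging over $[\frac{11}4,3]$. Let $H'$ be the average over $x\in[-2,-\frac74]$ of
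\[
\frac{m[H_1\,|\,\cF_{[x,\infty)}]}{w_x},\qquad
w_x:=m[A\,|\,\cF_{[x,\infty)}]=X(x)^2+\delta\Big(x+\frac72\Big).
\]
Then $H'$ is admissible in (\ref{harm}). Since $\nabla\varphi$ is supported in $J'$ and
$\cF_{J'}$-measurable,
$\int\langle\nabla\varphi,\nabla H'\rangle d\mu
=\int\langle\nabla\varphi,\nabla(\chi H)\rangle dm$.

We compute $\nabla H'$ as in (\ref{Q}). By the conditional Cauchy--Schwarz inequality,
the term containing $\nabla H_1$ has squared $L^2(\mu)$ norm at most
$\int\|\nabla H_1\|^2A^{-1}dm\leq\beta^{-4}\|\nabla H_1\|_2^2$. For the derivatives in
$X(x)$ we use $w_x\geq\delta$ and (\ref{Z}) with $\ell=\delta$. They contribute at most
$C\|\nabla H_1\|_2^2+C\delta^{-2}\|H_1\|_2^2$. A second use of (\ref{Z}) gives
\[
\cD_0(H')\preceq\|\nabla(\chi H)\|_2^2+\delta^{-2}\|\chi H\|_2^2.
\]
Only the gradient on $[-4,4]$ has been used, so the transfer argument gives point 3
under $\hn$. \quad$\square$

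\section{Estimates on potentials}

We work in a window. Let $\theta_\lambda$ be an independent exponential time of rate
$\lambda$. For $V\geq0$ set
\[
G_\lambda:=\lambda(\lambda-L)^{-1},\qquad
K_\lambda(V)(X):=1-\E_X\exp\Big(-\int_0^{\theta_\lambda}V(u_t)\,dt\Big).
\]
Let $\dist_R(F)$ be the distance in $L^1(\hn)+L^2(\hn)$ from $F$ to the
$\cF_{[-R,R]}$-measurable functions. Both $G_\lambda$ and conditional expectations
contract this norm. The next lemma is an estimate of finite speed of propagation.

\begin{lemma}\label{local}
Let $\lambda\geq\ep^{-2}$, $3\leq R\leq1/(16S)$ and $n\geq1$. Let $F$ and $V$ be
$\cF_{[-R,R]}$-measurable. Consider one of the cases:
\begin{itemize}
\item $w=G_\lambda F$ and $N=\lambda\|F\|_2^2$;
\item $w=G_\lambda F$ with $F$ bounded Lipschitz, and $N=\cE(F)$;
\item $w=K_\lambda(V)$ and $N=\|V\|_1$.
\end{itemize}
Then there is an $\cF_{[-2R,2R]}$-measurable $w'$ with
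$\cE_\lambda(w-w')\leq C_n(\ep/R)^nN$.
\end{lemma}
{\bf Proof.} Let ${\mathfrak a}(H):=\cE_\lambda(H)+\int VH^2d\hn$, with $V=0$ in the
first two cases. Then ${\mathfrak a}(w,H)$ is the integral of $H$ against $\lambda F$
or $V$. Let $Q$ average over an interval of length $R/n$ in $[R,2R]$. It is symmetric
and commutes with multiplication by $F$ and $V$. So by (\ref{Q})
\[
{\mathfrak a}(w-Qw,H)={\mathfrak a}(w,QH)-{\mathfrak a}(Qw,H)
=\tfrac12(\nabla w,{\cal Z}H)-\tfrac12({\cal Z}w,\nabla H).
\]
The right side does not change if we subtract from $w$ a function $w_0$ of the
profile to the left of the interval. By (\ref{Z}) with $\ell=(R/\lambda)^{1/3}$,
\[
{\mathfrak a}(w-Qw)\leq C_n\delta^{-1}(R^2\lambda)^{-2/3}\,{\mathfrak a}(w-w_0)
\leq C_n\frac\ep R\,{\mathfrak a}(w-w_0).
\]
Start with $w_0=F$ in the second case and $w_0=0$ otherwise, so that
${\mathfrak a}(w-w_0)\leq N$. Iterate over $n$ consecutive intervals. Do the same on
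the left, and apply both final operators to $w$. They are bounded for
$\cE_\lambda$, and by the Markov property of $X$ the result is
$\cF_{[-2R,2R]}$-measurable. \quad$\square$

\medskip
We now collect all the errors in one function. Let $\Lambda:=\ep^{-2}$ and
\[
\cO:=\{X>0\hbox{ on }[-4,-3],\ T\in[0.45,0.55]\},
\]
\[
\Omega:=\{\chi=1,\ T\in[0,1],\ |\varphi-T|\leq\ep^8\}.
\]
Let $s$ range over the numbers $2^i\ep^7\leq\ep^3$, $i\geq0$. For each $s$ set
\[
\lambda:=\delta^{7/6}s^{-2},\qquad\psi:=G_\lambda\varphi,\qquad z_s:=\psi-\varphi,
\]
so that $L\psi=\lambda z_s$, and
\[
V_s:=\frac1{s^2}\int|\nabla\psi(y)|^2\,\Big[\frac{2000\,|y-\psi|}s-1\Big]\,dy,\qquad
K_s:=K_\lambda(V_s),
\]
\[
M_s:=|G_\lambda(\chi e^{i\psi/s})|+1-G_\lambda\chi.
\]
Here $V_s$ measures the part of $\nabla\psi$ away from the edge, and $M_s$ is small
only if the edge is likely to move by about $s$ in time $1/\lambda$. Finally let
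\[
{\mathfrak j}(X):=1\wedge\ep^{-8}\,\E_X|\varphi(u_\theta)-\varphi(X)|^2,\qquad
\theta:=\theta_{\ep^{-10}},
\]
\[
\fb:=1_{\Omega^c}+1_\Omega\,{\mathfrak j}+\sum_s\fb_s,\qquad
\fb_s:=\frac{|z_s|}s+1_\Omega(M_s+K_s).
\]

\begin{proposition}\label{errors}
In every window, $1\lesssim\hn(\cO)\lesssim1$ and:
\begin{itemize}
\item[1.] $\int_\cO(1\wedge G_\Lambda\fb)\,d\hn\preceq\delta^{1/60}$.
\item[2.] $\dist_R(G_\Lambda\fb)\leq\ep^{11}R^{-2}$ for $40\leq R\leq1/(8S)$.
\end{itemize}
\end{proposition}
{\bf Proof.} The bounds on $\hn(\cO)$ follow from (B1) and (\ref{dens}). By reversal
and (B1) we also have
\begin{equation}\label{killed}
m(T>x,\ X(x)\in db)\lesssim b\,db,\qquad x\geq-2.
\end{equation}

\noindent{\bf Step 1.}
We have $\cE_\lambda(z_s,\cdot)=-\cE(\varphi,\cdot)$, so
$\cE_\lambda(z_s)\lesssim1/\delta$ and $\|z_s\|_2\lesssim\delta^{-2}s$. Testing with
$\chi^2z_s$ gives
\[
\cE_\lambda(\chi z_s)=\frac12\int z_s^2\|\nabla\chi\|^2d\hn-\cE(\varphi,\chi^2z_s).
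\]
Point 3 of Proposition \ref{phi} now yields
\begin{equation}\label{corr}
\cE_\lambda(\chi z_s)\preceq\delta^{4/3},\qquad\|\chi z_s\|_2\preceq\delta^{1/12}s.
\end{equation}

\noindent{\bf Step 2.}
The function $k(b):=E_be^{i\zeta}$ is a multiple of $b^\alpha$ times the Macdonald
function of order $\alpha$ at $(1-i)b$. Hence $|k(b)|+|k'(b)|\lesssim e^{-b/2}$. The
martingale $1_{(T>-2)}\Pi_xe^{iT/s}$, $|x|\leq2$, has integrand
\[
y_x=1_{(T>x)}\,e^{ix/s}s^{-1/2}\,k'(X(x)/\sqrt s).
\]
By (\ref{killed}), $\|y\|_2\lesssim1$ and $\|y\|_1\lesssim\sqrt s$, and the initial
value has $L^1$ norm $\lesssim s$. The final value is $e^{iT/s}$ when $T\in[0,1]$. By
(\ref{P}) and point 1 of Proposition \ref{phi}, for $|H|\leq1$,
\[
\Big|\int\chi He^{i\varphi/s}d\hn\Big|\preceq
\ell\delta^{-1/2}\|\nabla(\chi H)\|_2+\sqrt{s/\ell}+\delta.
\]
Let $w:=G_\lambda(\chi e^{i\varphi/s})$, so that
$\cE_\lambda(w)=\lambda\int\chi e^{i\varphi/s}\bar w\,d\hn$. Taking $H=\bar w$ and
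$\ell=\delta^{-1/15}s$, we obtain
\begin{equation}\label{move}
\|G_\lambda(\chi e^{i\varphi/s})\|_2^2\preceq\lambda\ell^2/\delta+\sqrt{s/\ell}
=2\delta^{1/30}.
\end{equation}

\noindent{\bf Step 3.}
Let $\chi'$ be a cut-off like $\chi$, equal to $1$ if $\tau\in[0.4,0.6]$ and
$A\geq3\beta^4$, and zero unless $\chi=1$. Let $\cO':=\cO\cap\{\chi'=1\}$. By (B2) and
(B3), $\hn(\cO\setminus\cO')\preceq\delta$. Start the process from $\hn$ restricted to
$\cO'$. By (\ref{LZ}) applied to $\chi'$, the paths which leave $\{\chi=1\}$ before
time $\theta_\Lambda+\theta_\lambda$ have measure $\preceq\ep^2$.

Let $w:=G_\Lambda1_{\cO'}\leq1$. Then $\int w\,d\hn\lesssim1$ and
$\int_{\cO'}G_\Lambda\fb\,d\hn=\int w\fb\,d\hn$. We bound each term.
\begin{itemize}
\item $1_{\Omega^c}$ contributes $\preceq\delta$, and ${\mathfrak j}$ contributes
$\lesssim\ep^2\cE(\varphi)$.
\item $|z_s|/s$ contributes $\preceq\delta^{1/12}$ on $\{\chi=1\}$ by (\ref{corr}), and
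$\preceq\ep\delta^{-2}$ elsewhere by Cauchy--Schwarz.
\item $M_s$ contributes $\preceq\delta^{1/60}$, by (\ref{corr}) and (\ref{move}).
\item On $\{\chi=1,\ |z_s|\leq s/4000\}$, the integral of $V_s/\lambda$ is
$\preceq\delta^{4/3}/(\lambda s^2)=\delta^{1/6}$, by (\ref{corr}) and point 2 of
Proposition \ref{phi}. By (\ref{LZ}) and (\ref{corr}), the paths on which
$|\chi z_s|$ exceeds $s/4000$ before $\theta_\lambda$ have measure
$\preceq\delta^{1/6}$. So $K_s$ contributes $\preceq\delta^{1/6}$.
\end{itemize}
There are $\preceq1$ values of $s$, and point 1 follows.

\medskip\noindent{\bf Step 4.}
The function $G_\Lambda\fb$ is built from functions of $X|_{[-4,3]}$ by Lipschitz
operations and at most three nested potentials; we write
$G_\Lambda1_{\Omega^c}=1-G_\Lambda1_\Omega$. All the Lipschitz constants, and all the
quantities $N$ of Lemma \ref{local}, are at most $\ep^{-C}$. At each stage we replace
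the argument by its local approximation and apply the lemma, which doubles the range.

Only $K_s$ needs a comment. Testing the equation for $\psi$ with $\psi H^2$ gives
$\int H^2\|\nabla\psi\|^2d\hn\lesssim\cE_\lambda(H)$. So if $V_s'$ is built from a local
approximation $\psi'$ of $\psi$, then
$\|V_s-V_s'\|_1\leq\ep^{-C}\cE_\lambda(\psi-\psi')^{1/2}$. Moreover
$\|K_\lambda(V_s)-K_\lambda(V_s')\|_1\leq\|V_s-V_s'\|_1/\lambda$.

We obtain $\dist_R(G_\Lambda\fb)\leq C_n\ep^{-C}(\ep/R)^{n/2}$, with $C$ independent of
$n$. A large fixed $n$ gives point 2. \quad$\square$

\section{Separation of the edges}

Let $v$ be a copy of $u$ which is conditionally independent of it given $(u_0,W)$.

\begin{theorem}\label{main}
There is $\delta_0>0$ such that, for all $\delta\in(0,\delta_0)$ and $t_0>0$:
\begin{itemize}
\item[1.] In their joint filtration, $u$ and $v$ are diffusions associated with
$\cE$. They have the same initial value and are driven by the same cylindrical
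Brownian motion.
\item[2.] With positive probability, the zero sets of $u_t$ and $v_t$ differ for a set
of times $t\leq t_0$ of positive measure.
\item[3.] $(u_t)_{t\leq t_0}$ is not measurable with respect to $(u_0,W)$.
\end{itemize}
\end{theorem}

We first let the two copies share only part of the noise. Let $P$ be the orthogonal
projection of $L^2(0,1)$ onto the functions constant on dyadic cells of length
$2^{-n}$. Let $v^n$ be a copy of $u$ conditionally independent of it given $(u_0,PW)$,
and let $({\cal H}_t)$ be the joint filtration.

We use the Yamada--Watanabe argument. Since $PW$ is a Brownian motion in the filtration
of $u$, the conditional law of $u|_{[0,t]}$ depends only on $u_0$ and $PW|_{[0,t]}$.
Hence both copies are Markov with generator $L$ with respect to $({\cal H}_t)$. Their
noises have the same image under $P$, and their images under $1-P$ are conditionally
independent martingales. So the cross-variation of the noises is $tP$. The same
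argument with $P=1$ proves point 1 of the theorem.

For a function $F$ of two profiles we write
\[
\E_t^\lambda F:=\E\big[F(u_{t+\theta_\lambda},v^n_{t+\theta_\lambda})\,\big|\,{\cal H}_t\big].
\]
If $\lambda\geq2\Lambda$, the density of $\theta_\Lambda+\theta_\lambda$ is at most twice
that of $\theta_\Lambda$. So a further time shift by $\theta_\lambda$ under
$\E_t^\Lambda$ costs at most a factor $2$.

\begin{proposition}\label{induction}
Let $p:=\delta^{1/100}$. For every $n$ and every window there is a function $g$ with
values in $[0,1]$ such that:
\begin{itemize}
\item[(i)] For all $t$, a.s.\ on $\{g(u_t)<1,\ g(v^n_t)<1\}$,
\[
\E_t^\Lambda\,1\big\{T(u),T(v^n)\in[0,1],\ |T(u)-T(v^n)|>\ep^3\big\}\geq\frac12.
\]
\item[(ii)] $\dist_R(g)\leq\ep^{10}R^{-2}$ for $40\leq R\leq1/(8S)$.
\item[(iii)] $\int_\cO g\,d\hn\leq p$.
\end{itemize}
\end{proposition}
{\bf Proof.} Fix $n$ and write $v$ for $v^n$. The children of a window $(x,S)$ are the
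windows $(x+Sy,\ep^4S)$ with $y\in10^{-2}\ep^4\,\mathbb Z\cap[-1,1]$. We argue by
induction from small to large windows. If $S\leq2^{-n}$, set $f:=0$. Otherwise let
$g_y$ be the functions attached to the children, and set
\[
f:=\sum_y1_{(T\in I_y)}\,g_y,\qquad I_y:=y+\ep^4[0.45,0.55].
\]
We define
\[
g:=\big[C_0\,G_\Lambda(\fb+f)-1\big],
\]
with a large absolute constant $C_0$. Let $r:=|T(u)-T(v)|$, and for a function $F$ of
one profile let $\overline F:=F(u)+F(v)$.

\medskip\noindent{\bf Step 1.}
We show that the edges spend little time at distance of order $s$:
\begin{equation}\label{occ}
\E_t^\Lambda\,1\{u,v\in\Omega,\ s\leq r\leq2s\}\lesssim
\E_t^\Lambda\,\overline{\fb_s}+\delta^{-7/6}\Lambda s.
\end{equation}
The difference $\Delta:=\psi(u)-\psi(v)$ has drift at most $\lambda\overline{|z_s|}$ in
absolute value. Its quadratic variation has rate
\[
q=\|\xi\|^2+\|\xi'\|^2-2\langle P\xi,P\xi'\rangle,\qquad
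\xi:=\nabla\psi(u),\quad\xi':=\nabla\psi(v).
\]
Apply It\^o's formula to the even convex function of $\Delta$ with second derivative
$1_{[-3s,3s]}$. Since $|\Delta|\leq1$,
\begin{equation}\label{tanaka}
\E_t^\Lambda\big[q\,1_{(|\Delta|\leq3s)}\big]\lesssim s\Lambda
+s\lambda\,\E_t^\Lambda\,\overline{|z_s|}.
\end{equation}

Let $\xi_0$ and $\xi_0'$ be the parts of $\xi$ and $\xi'$ within $s/1000$ of $\psi(u)$
and $\psi(v)$. If the cells, in the units of the window, are longer than $s/10$, then
$\|P\xi_0\|^2\leq\|\xi_0\|^2/50$, and likewise for $\xi_0'$. If they are not and
$|\Delta|\geq s/2$, then $P\xi_0$ and $P\xi_0'$ have disjoint supports. In both cases
\begin{equation}\label{indep}
\|\xi\|^2+\|\xi'\|^2\lesssim q+s^2\,\overline{V_s}.
\end{equation}

Suppose that at some time $u,v\in\Omega$, $s\leq r\leq2s$,
$\overline{|z_s|}\leq s/10$ and $M_s(u)\leq0.3$. The last condition gives
$|G_\lambda e^{i\psi/s}|(u)\leq0.3$. So $\psi(u)$ moves by $s/10$ within time
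$\theta_\lambda$ with probability at least $1/3$.

Stop at the first of three times: after $\theta_\lambda$; when $\psi(u)$ or $\psi(v)$
has moved by $s/10$; when $\int\overline{V_s}\,dt$ reaches a small constant $c_1$. Until
then $s/2\leq|\Delta|\leq3s$. We stop for the second reason with probability at least
$1/3-C\overline{K_s}/c_1$. Apply It\^o's formula to the sum of the squares of the two
displacements, and use (\ref{indep}). This gives
\[
\frac{s^2}{100}\Big(\frac13-\frac{C\overline{K_s}}{c_1}\Big)\lesssim
\frac1\lambda\,\E^\lambda\big[q\,1_{(|\Delta|\leq3s)}\big]+c_1s^2
+s\,\E^\lambda\,\overline{|z_s|}.
\]
Fix $c_1$ small enough. Then at every time
\[
1\{u,v\in\Omega,\ s\leq r\leq2s\}\lesssim\overline{\fb_s}
+\frac1s\,\E^\lambda\,\overline{|z_s|}
+\frac1{\lambda s^2}\,\E^\lambda\big[q\,1_{(|\Delta|\leq3s)}\big].
\]
Applying $\E_t^\Lambda$ and (\ref{tanaka}) proves (\ref{occ}).

If $S\leq2^{-n}$, the cells are longer than $s/10$, and (\ref{indep}) holds for all
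values of $\Delta$. In that case (\ref{occ}) holds with $0\leq r\leq2s$.

\medskip\noindent{\bf Step 2.}
Let $S>2^{-n}$. Suppose that at some time $u,v\in\Omega$, $r\leq\ep^7$ and
$\overline f<1$. Then both edges lie in some $I_y$, with $g_y(u),g_y(v)<1$. Apply (i) to
this child. After an exponential time of rate $\ep^{-10}$, with probability at least
$1/2$, the two edges of the child lie in $y+\ep^4[0,1]$ and are more than $\ep^7$ apart.

If both profiles are then in $\Omega$, and neither value of $\varphi$ has moved by
$\ep^4$, then $T>y-3\ep^4$ for both. The edges of the child are then those of the
parent. Therefore
\[
\frac12\,1\{u,v\in\Omega,\ r\leq\ep^7\}\leq\overline f+\overline{1_\Omega{\mathfrak j}}
+\E^{\ep^{-10}}\Big[\overline{1_{\Omega^c}}+1\{u,v\in\Omega,\ \ep^7<r\leq\ep^3\}\Big].
\]
Combine this with (\ref{occ}) and sum over $s$. For all windows we get
\[
\E_t^\Lambda\big(1-1\{u,v\in\Omega,\ r>\ep^3\}\big)\leq
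C_1\big(G_\Lambda(\fb+f)(u_t)+G_\Lambda(\fb+f)(v_t)\big)+C_1\ep\delta^{-7/6},
\]
with $C_1$ absolute. The choice $C_0:=16C_1$ gives (i).

\medskip\noindent{\bf Step 3.}
There are $\lesssim\ep^{-4}$ children, and the measure $\hn$ of the parent is smaller
than that of a child. Apply (ii) to each child at range $R/(4\ep^4)$. This gives
\[
\dist_{R/2}(f)\lesssim\ep^{-4}\cdot\ep^{10}\cdot\ep^8R^{-2}.
\]
Since $\|f\|_2\lesssim1$, Lemma \ref{local} and point 2 of Proposition \ref{errors} give
$\dist_R(g)\lesssim\ep^{11}R^{-2}$. This proves (ii).

\medskip\noindent{\bf Step 4.}
It remains to prove (iii). Markov's inequality would only give $Cp$, so we use that the
bad events of the children average out in time. Let $g_y'$ be the conditional
expectation of $g_y$ given the profile within $40\ep^4$ of $y$, and let
$f_y:=1_{(T\in I_y)}g_y'$. By (ii) for the children, $f-\sum_yf_y$ has norm
$\lesssim\ep^6$ in $L^1+L^2$.

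Let $x_y:=y-41\ep^4$. We claim that, under $m$,
\begin{equation}\label{harnack}
\Pi_{x_y}f_y\lesssim\sqrt p\ e_y,\qquad e_y:=1_{(T>x_y)}\exp\big(-cX(x_y)^2/\ep^4\big).
\end{equation}
Work in the units of the child. Let $\pi(b')$ be the conditional mean of $f_y$ given
$X(-40)=b'$ and no earlier zero. By (ii), (iii) and (\ref{dens}) for the child,
$\int\pi(b')b'^{\delta-1}db'\lesssim p$. By (B1), $\pi(b')\lesssim e^{-cb'^2}$.
Integrating $\pi$ against the killed transition density of (B1) at time $1$ and using
Cauchy--Schwarz gives (\ref{harnack}).

Let $\Sigma:=\sum_ye_y$. By (\ref{killed}), $\int\Sigma\,dm\lesssim1$. By (B1), the
conditional mean given $\cF_{(-\infty,x_y]}$ of the sum of the terms from $y$ onwards is
bounded. Hence $\int\Sigma^7dm\lesssim1$, and
\[
\sum_y\Pi_{x_y}f_y\leq Cp^{1/4}+f',\qquad
f':=C\sqrt p\ \Sigma\,1_{(\Sigma>p^{-1/4})},\qquad\|f'\|_1\lesssim p^2.
\]

The remainder $f'':=\sum_y(f_y-\Pi_{x_y}f_y)$ is a sum of stochastic integrals over the
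intervals $[x_y,x_y+81\ep^4]$, which have bounded overlap. The conditional variance of
$f_y$ is $\lesssim e_y$. By (\ref{killed}), the total integrand has $L^2$ norm
$\lesssim1$ and $L^1$ norm $\lesssim\sum_y\ep^2\int\sqrt{e_y}\,dm\lesssim\ep^2$.

Let $w:=G_\Lambda f''$, and let $H$ be $w$ truncated to $[-1,1]$. By (\ref{P}) with
$\ell=\ep^2$,
\[
\int wH\,d\hn+\ep^2\cE(H)=\int f''H\,d\hn\lesssim\ep^2\delta^{-1/2}\cE(H)^{1/2}+\ep.
\]
Hence $\int(|w|\wedge w^2)\,d\hn\lesssim\ep$, and $\int_\cO|w|\,d\hn\lesssim\sqrt\ep$.

For small $\delta$, the constant $C_0Cp^{1/4}$ is absorbed by the $-1$ in the definition
of $g$. With point 1 of Proposition \ref{errors} we obtain
\[
\int_\cO g\,d\hn\preceq\delta^{1/60}+p^2+\sqrt\ep.
\]
The constants depend neither on the window nor on $n$. So the integral is at most
$p=\delta^{1/100}$ for $\delta$ below an absolute $\delta_0$. \quad$\square$

\medskip\noindent
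{\bf Proof of Theorem \ref{main}.} Point 1 was proved above. Fix a window $(\frac12,S)$,
with $S$ so small that the time $\theta:=\theta_\Lambda$, in the original units, exceeds
$t_0$ with probability at most $1/4$. By (iii), the set $\cO\cap\{g<1\}$ carries at least
half of the mass of $\cO$. Since $u_0=v_0^n$, (i) gives
\[
\PP\big(\theta\leq t_0,\ |T(u_\theta)-T(v^n_\theta)|\geq\ep^3\big)\geq\frac18\,\PP(u_0\in\cO)>0
\]
for every $n$.

The $\sigma$-fields of $(u_0,PW)$ increase to that of $(u_0,W)$. By martingale
convergence applied to products of bounded functions, $(T(u_t),T(v^n_t))$ converges in
law to $(T(u_t),T(v_t))$ for each $t$. The set $\{|x-x'|\geq\ep^3\}$ is closed, so the
last inequality holds with $v$ in place of $v^n$. This is point 2. If $(u_t)_{t\leq t_0}$
were a function of $(u_0,W)$, it would coincide with $(v_t)_{t\leq t_0}$. This proves
point 3. \quad$\square$

\begin{corollary}
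Let $\delta<\delta_0$, and let $u^k$ be processes which are measurable functions of
$(u_0,W)$, for instance solutions of regularized or discretized equations. If
$(u_0,W,u^k)$ converges in law to $(u_0,W,u)$, then no subsequence of $u^k$ converges
in probability.
\end{corollary}
{\bf Proof.} A limit in probability $u'$ would be a function of $(u_0,W)$, and
$(u_0,W,u')$ would have the law of $(u_0,W,u)$. This contradicts point 3 of Theorem
\ref{main}. \quad$\square$

\end{document}
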